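\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathsf Q}
\newcommand{\C}{\mathsf C}
\newcommand{\M}{\mathsf M}
\newcommand{\cp}{\mathsf c_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness of the optimal matching between Poisson processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean transport cost between two independent Poisson processes in $\R^d$, $d\ge2$, has exactly one minimiser, for every power cost for which it is finite. The minimiser is a matching determined by the points, and it attracts all almost optimal matchings in large cubes. The proof compares two transformations which preserve the Palm measure.
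\end{abstract}
\maketitle

\section{Introduction}

Let $x_1,\dots,x_n,y_1,\dots,y_n\in\R^d$ and $p>0$. The Euclidean matching problem is
\begin{equation}\label{eq:finite}
\min_{\sigma\in S_n}\sum_{i=1}^n\norm{x_i-y_{\sigma(i)}}^p .
\end{equation}
For independent uniform points in a cube, the size of this minimum is well understood \cite{AKT84,BB13,GT21}. The minimiser is almost surely unique, but this says little about large $n$. The partner of a typical point might be sensitive to points arbitrarily far away, and matchings of almost equal cost might differ in a positive fraction of their edges. For the mean field assignment problem Aldous \cite{Al01} excluded the latter, a property he called asymptotic essential uniqueness.

In this article we prove uniqueness for the Euclidean problem in infinite volume. Let $\xi$ and $\eta$ be independent Poisson processes of unit intensity and put $\Lambda_L=[-L/2,L/2)^d$. An \emph{equivariant coupling} is a random array $q:\xi\times\eta\to[0,1]$ with unit row and column sums such that the law of $(\xi,\eta,q)$ is translation invariant. It may use additional randomness. The mean transport cost is
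\begin{equation}\label{eq:cp}
\cp=\inf_q\E\Big[\sum_{x\in\xi\cap\Lambda_1}\sum_{y\in\eta}q(x,y)\norm{x-y}^p\Big].
\end{equation}
By \cite{HPPS09} it is finite for all $p>0$ if $d\ge3$, and exactly for $p<1$ if $d=2$. Minimisers exist by compactness. If one marginal is absolutely continuous, uniqueness follows by averaging two minimisers, since every minimiser is induced by a map \cite{HS13,Hu16}. For two point processes this argument fails. Two optimal matchings could differ along bi-infinite alternating paths, and no finite rearrangement detects this.

To exclude such paths we adopt the point of view of Huesmann and M\"uller \cite{HM24}, which builds on \cite{LT09}: an equivariant coupling is an object of finite mass on the Palm space, and it can be studied through motions of that space. Two motions preserve the Palm measure in our situation. The first advances the root along its alternating path. The second displaces the root by a vector $t$ and leaves all other points where they are. We attach to each point the length of the interval of its admissible dual prices and call it the \emph{gap}. The gap is constant along alternating paths. Using the first motion, it can therefore be read off arbitrarily far from the root, so the second motion cannot change its distribution. On the other hand, the second motion shifts the gap by an explicit positive amount. Since the Mecke formula shows that the gap is finite, this is a contradiction.

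We obtain the following theorem (Corollary \ref{cor:main} contains a more general version).

\begin{thm}\label{thm:main}
Let $d\ge3$ and $p>0$, or $d=2$ and $0<p<1$.
\begin{enumerate}
\item Problem \eqref{eq:cp} has exactly one minimiser $\M$. It is a perfect matching, it is a measurable function of $(\xi,\eta)$, and it commutes with isometries.
\item Let $N_L$ be random partial matchings between $\xi\cap\Lambda_L$ and $\eta\cap\Lambda_L$ with
\begin{equation}\label{eq:almost}
\lim_{L\to\infty}L^{-d}\,\E|N_L|=1,\qquad \limsup_{L\to\infty}L^{-d}\,\E\sum_{(x,y)\in N_L}\norm{x-y}^p\le\cp .
\end{equation}
Then $\E|N_L\setminus\M|=o(L^d)$.
\end{enumerate}
\end{thm}

In Corollary \ref{cor:finite} we deduce that $\M$ is the local limit of the minimisers of \eqref{eq:finite} and that this problem is asymptotically essentially unique. For $p\ge1$ that deduction also uses the convergence of the cost from \cite{HW26}.

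The proof of Theorem \ref{thm:main} has three steps. We first approximate \eqref{eq:cp} by problems in cubes in which points may stay unmatched at a high price, and we bound the gap uniformly. We then show that the limits of these problems, even after a small perturbation of the cost, have no alternating paths. Finally, we vary the perturbation to reach all minimisers.

\subsection{Connection to the literature.}
Invariant matchings of Poisson processes were studied in \cite{HPPS09}. Holroyd \cite{Ho11} and Holroyd, Janson and W\"astlund \cite{HJW22} consider \emph{$p$-minimal} matchings, whose cost cannot be lowered by rematching finitely many edges; see also \cite{AG26}. On the line, \cite{HJW22} proves for $p<1$ that the minimal matching is unique and a factor, that is, an equivariant function of the points. In higher dimensions that paper gives existence, and leaves uniqueness and the factor property open. Corollary \ref{cor:main} provides a $p$-minimal factor throughout the range of Theorem \ref{thm:main}, and for $p<1$ it gives uniqueness among invariant minimal matchings of finite mean cost. We do not treat non-invariant matchings. For $d=2$ and $p=2$ no invariant minimal matching exists \cite{HMO23}.

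Huesmann and Wachtel \cite{HW26} recently identified the thermodynamic limit of the optimal cost with the mean cost for $d\ge3$ and $p\ge1$. Our result concerns the minimisers instead of the value. Quantitative forms of essential uniqueness for Euclidean problems were predicted in \cite{AP03}; our proof gives no rate.

The question is analogous to the uniqueness of ground states in disordered systems \cite{NS01}. Krishnan and Ray \cite{KR24} prove such a result for the lattice monomer-dimer model, in which vertices can stay unmatched at a finite cost. From this area we borrow the idea, due to Aizenman and Wehr \cite{AW90}, that limits of finite volume minimisers remember their response to local changes of the disorder. The approximation argument in Proposition \ref{prop:invariance} is modelled on Lyons and Schramm \cite{LS99}. The extremal prices come from the theory of assignment games \cite{De82,Le83}.

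\subsection{Structure of the article.}
Section \ref{sec:setup} rewrites \eqref{eq:cp} on the Palm space. In Section \ref{sec:prices} we introduce the gap, compute its response to moving a point, and bound it. Section \ref{sec:paths} rules out alternating paths and proves Theorem \ref{thm:main}.

\section{Setup}\label{sec:setup}

Fix $d\ge2$ and $p>0$. We write $c(x,y)=\norm{x-y}^p$ and denote by $B_R$ the ball of radius $R$ around the origin. Let $\Omega$ be the space of pairs $\omega=(\xi,\eta)$ of locally finite subsets of $\R^d$, with the flow $\theta_z\omega=(\xi-z,\eta-z)$. Points of $\xi$ are \emph{red}, points of $\eta$ are \emph{blue}, and elements of $\xi\times\eta$ are \emph{edges}. Under the probability measure $\Q$, let $\xi$ be a Poisson process of unit intensity. We allow $\eta$ to be \emph{any} stationary simple point process of unit intensity which is independent of $\xi$. Our standing assumption is $\cp<\infty$.

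We use the Mecke formula $\E\sum_{x\in\xi}f(x,\xi)=\int\E f(x,\xi\cup\{x\})\,dx$, see \cite{LP17}. It implies that the Palm measure $\Q_\xi$ is the law of $(\xi\cup\{0\},\eta)$. On rooted edges $(\omega,y)$ we consider the $\sigma$-finite measure
\[
\C(A)=\E_{\Q_\xi}\sum_{y\in\eta}\one_A(\omega,y).
\]
A function $\varphi$ of rooted edges is identified with the equivariant function $\varphi(\omega;x,y)=\varphi(\theta_x\omega,y-x)$ of all edges, and we often omit $\omega$. For $\varphi\ge0$ the mass transport principle gives
\begin{equation}\label{eq:mtp}
\av\varphi:=\int\varphi\,d\C=\E_\Q\sum_{x\in\xi\cap\Lambda_1}\sum_{y\in\eta}\varphi(x,y)=\E_\Q\sum_{y\in\eta\cap\Lambda_1}\sum_{x\in\xi}\varphi(x,y).
\end{equation}
By the same principle, an equivariant bijection of a set of edges preserves the restriction of $\C$ to that set.

\begin{defi}
A \emph{subcoupling} is an equivariant function $m\ge0$ whose row and column sums are a.s.\ at most one. It is a \emph{coupling} if $\av m=1$, or equivalently if all these sums equal one. A coupling is \emph{optimal} if $\av{mc}=\cp$. A coupling with values in $\{0,1\}$ is a \emph{matching} and is identified with its set of edges.
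\end{defi}

\begin{rem}\label{rem:random}
Let $q$ be an equivariant coupling as in \eqref{eq:cp}. The measure $\varphi\mapsto\E\sum_{x\in\xi\cap\Lambda_1}\sum_yq(x,y)\varphi(x,y)$ has a density $m$ with respect to $\C$, and $m$ is a coupling with the same cost as $q$. Hence $\cp=\inf_m\av{mc}$. If $m$ is a matching, then $q$ vanishes outside its edges, so that $q=m$ a.s.
\end{rem}

Weak convergence will always mean weak-$*$ convergence in $L^\infty$. Bounded sequences have weakly convergent subsequences.

\begin{lem}\label{lem:compact}
Let $m_k$ be subcouplings with $\av{m_k}\to1$ and $\limsup_k\av{m_kc}\le\cp$. Then $\av{m_kc}\to\cp$, and every weak limit point of $(m_k)$ is an optimal coupling.
\end{lem}
\begin{proof}
Let $m$ be the limit along a subsequence. Testing with $f(\omega)\one_{B_R}(y)$ and $f(\theta_y\omega)\one_{B_R}(y)$ for bounded $f\ge0$ shows that $m$ is a subcoupling. Edges longer than $R$ carry $m_k$-mass at most $R^{-p}\av{m_kc}$, so $\av m=1$. Testing with $c\one_{B_R}(y)$ gives $\cp\le\av{mc}\le\liminf\av{m_kc}$ along the subsequence.
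\end{proof}

In particular, optimal couplings exist.

For a configuration with $0\in\xi$ and $t\in\R^d$, let $\omega^t$ be obtained by moving the red point at the origin to $t$. We identify the edges of $\omega^t$ with those of $\omega$ in the obvious way. Under $\Q_\xi$ the configuration $\theta_t\omega^t$ again has law $\Q_\xi$. Therefore
\[
T_t(\omega,y)=(\theta_t\omega^t,y-t)
\]
is a transformation which preserves $\C$.

\begin{rem}\label{rem:selection}
We will evaluate equivariant functions at an edge $e$ of $\omega$ or $\omega^t$ which is selected measurably, under $\Q_\xi$ or under a finite measure absolutely continuous with respect to $\C$. Almost surely no edge lies in a given $\C$-null set. Thus the law of the rooted edge $e$ is absolutely continuous with respect to $\C$. Consequently, if $\varphi_k\to\varphi$ weakly, then $\varphi_k(e)\to\varphi(e)$ weakly. Likewise, convergence in measure implies convergence in probability at $e$. Countably many selections exhaust all edges.
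\end{rem}

Finally, for $y\ne y'$ the functions $c(\cdot,y)$ and $c(\cdot,y)-c(\cdot,y')$ are real analytic and non-constant on the connected set $\R^d\setminus\{y,y'\}$. Hence
\begin{equation}\label{eq:null}
\text{their level sets and their sets of critical points are Lebesgue null.}
\end{equation}

\section{Price structure of finite matchings}\label{sec:prices}

Let $I,J$ be finite sets and $w:I\times J\to\R$. Denote by $W(I,J)$ the maximal total weight of a partial matching between $I$ and $J$. A \emph{price system} is a pair of functions $a:I\to[0,\infty)$, $b:J\to[0,\infty)$ such that
\[
s(x,y):=a(x)+b(y)-w(x,y)\ge0\qquad\text{and}\qquad\sum_Ia+\sum_Jb=W(I,J).
\]
We call $s$ the \emph{slack}. Every array $m\ge0$ with row and column sums at most one satisfies
\begin{equation}\label{eq:weakdual}
0\le\sum ms\le W(I,J)-\sum mw .
\end{equation}
Edges of a maximal weight matching have zero slack, and its unmatched points have zero price. We rely on the following result of Demange \cite{De82} and Leonard \cite{Le83}, see also \cite[Chapter 8]{RS90}. It is usually stated for $w\ge0$, but replacing $w$ by its positive part changes neither $W$ nor the price systems.

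\begin{thm}\label{thm:DL}
There are price systems $(a^+,b^-)$ and $(a^-,b^+)$ such that for all $x\in I$ and $y\in J$
\[
a^+(x)=W(I,J)-W(I\setminus x,J),\qquad b^+(y)=W(I,J)-W(I,J\setminus y).
\]
\end{thm}

\begin{defi}
We write $s^+$ for the slack of $(a^+,b^-)$ and $s^-$ for the slack of $(a^-,b^+)$. The \emph{gap} of $x\in I$ is $\gamma(x)=a^+(x)-a^-(x)$.
\end{defi}

Every price system satisfies $W(I\setminus x,J)\le W(I,J)-a(x)$, so $\gamma\ge0$. Since $\gamma(x)=s^+(x,y)-s^-(x,y)+b^+(y)-b^-(y)$ for each $y$, we have
\begin{equation}\label{eq:gapconst}
|\gamma(x)-\gamma(x')|\le(s^++s^-)(x,y)+(s^++s^-)(x',y).
\end{equation}

The next lemma describes how the gap responds when one row of $w$ is changed. A tilde marks quantities computed from $\tilde w$.

\begin{lem}\label{lem:move}
Let $w$ and $\tilde w$ agree outside the row $x_0$, and let $M$ and $\tilde M$ be maximal weight matchings for them. Let $y_0\ne y'$ be such that $(x_0,y_0)\in M$ and $\tilde M$ matches $x_0$ to $y_0$ or to $y'$. Assume that
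\[
\sigma:=\tilde s^-(x_0,y')<\delta:=(\tilde w-w)(x_0,y_0)-(\tilde w-w)(x_0,y').
\]
Then $(x_0,y_0)\in\tilde M$ and $\tilde\gamma(x_0)\ge\gamma(x_0)+\delta-\sigma$.
\end{lem}
\begin{proof}
Write $I^\circ=I\setminus x_0$, $w(y)=w(x_0,y)$ and $\tilde w(y)=\tilde w(x_0,y)$. The best matching containing $(x_0,y)$ has weight $k(y)=w(y)+W(I^\circ,J\setminus y)$, and the second term does not depend on the row $x_0$. As $k(y_0)\ge k(y')$, we get
\begin{equation}\label{eq:margin}
\tilde k(y_0)-\tilde k(y')\ge\delta>0 .
\end{equation}
Hence $(x_0,y_0)\in\tilde M$. The numbers
\[
W^\circ=W(I^\circ,J),\qquad W_0=W(I^\circ,J\setminus y_0),\qquad W_1=W(I^\circ,J\setminus\{y_0,y'\})
\]
are the same for $w$ and $\tilde w$. We have $a^+(x_0)=w(y_0)+W_0-W^\circ$ and
\[
a^-(x_0)=w(y_0)-b^+(y_0)=W(I,J\setminus y_0)-W_0\ge w(y')+W_1-W_0 .
\]
Therefore
\begin{equation}\label{eq:gapupper}
\gamma(x_0)\le w(y_0)-w(y')+2W_0-W^\circ-W_1 .
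\end{equation}

We claim that some $\tilde w$-maximal matching of $(I,J\setminus y')$ contains $(x_0,y_0)$. Take any such maximal matching $N$. Let $P$ be the component of $y'$ in $\tilde M\triangle N$, which is a possibly empty path starting at $y'$. The matchings $\tilde M\triangle P$ and $N\triangle P$ together have the same weight as $\tilde M$ and $N$, and $N\triangle P$ is not heavier than $\tilde M$. So $\tilde M\triangle P$ is also maximal for $(I,J\setminus y')$. This proves the claim if $(x_0,y_0)\notin P$.

Suppose that $(x_0,y_0)\in P$. Starting from $y'$, the path traverses the edges of $\tilde M$ from $J$ to $I$. Its initial segment up to $x_0$, closed by the edge $(x_0,y')$, is thus an alternating cycle for $\tilde M$. The weight of $N$ is $\tilde W(I,J)-\tilde b^+(y')$, which is the sum of the prices $(\tilde a^-,\tilde b^+)$ over $I$ and $J\setminus y'$. Hence $\tilde s^-$ vanishes on $N$, as it does on $\tilde M$. Switching $\tilde M$ along the cycle gives a matching which contains $(x_0,y')$ and has weight $\tilde k(y_0)-\sigma$. This contradicts \eqref{eq:margin}, and the claim follows.

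The claim yields $\tilde b^+(y')=W_0-W_1$, so $\tilde a^-(x_0)=\tilde w(y')-W_0+W_1+\sigma$. Together with $\tilde a^+(x_0)=\tilde w(y_0)+W_0-W^\circ$ this gives
\[
\tilde\gamma(x_0)=\tilde w(y_0)-\tilde w(y')+2W_0-W^\circ-W_1-\sigma .
\]
We conclude by comparing with \eqref{eq:gapupper}.
\end{proof}

We apply this to the point processes. Let $U$ be uniform on $\Lambda_1$ and independent of $\omega$, and tile $\R^d$ by the cubes $L(U+k+\Lambda_1)$, $k\in\mathbb Z^d$. Set
\[
\kappa=\min\{p,1\},\qquad\lambda=L^{\kappa/2},\qquad w=2\lambda-c .
\]
In each cube take the maximal weight matching of the points in that cube. It is a.s.\ unique by \eqref{eq:null} and the Mecke formula. Let $M_L$ be the union of these matchings, and let $\gamma_L$ and $s_L^\pm$ be the corresponding gaps and slacks. On edges between different cubes we put $s^\pm_L=0$. These objects are equivariant functions of $\omega$ and the tiling. From now on expectations and $\av\cdot$ include the average over $U$, and a bar denotes the average over $U$ alone.

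For a subcoupling $m$, possibly depending on $U$, define
\[
J_L(m)=2\lambda-\av{mw}=\av{mc}+2\lambda(1-\av m).
\]
By \eqref{eq:weakdual}, $M_L$ minimises $J_L$ among subcouplings supported on edges within cubes. We set $v_L=J_L(M_L)$. For a coupling $m$, let $m^L$ be its restriction to these edges. An edge $(x,y)$ joins different cubes with probability at most $\min\{1,\sqrt d\norm{x-y}/L\}$, so Jensen's inequality gives
\begin{equation}\label{eq:cross}
2\lambda(1-\av{m^L})\le2d^{\kappa/2}\av{mc}^{\kappa/p}L^{-\kappa/2}.
\end{equation}

\begin{lem}\label{lem:cubes}
We have $v_L\to\cp$, and all weak limit points of $\overline{M_L}$ are optimal couplings. There are numbers $\varepsilon_L>0$ with $\varepsilon_L\to0$ such that every optimal coupling $m$ satisfies
\begin{equation}\label{eq:tight}
\av{m\,s_L^\pm}\le J_L(m^L)-v_L\le\varepsilon_L .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:cross}, $v_L\le J_L(m^L)\le\cp+CL^{-\kappa/2}$, uniformly over optimal $m$. Since $\lambda\to\infty$, it follows that $\av{M_L}\to1$, and Lemma \ref{lem:compact} applies to $\overline{M_L}$. This gives the first two assertions and the second inequality in \eqref{eq:tight}. The first inequality is the expectation of \eqref{eq:weakdual} per unit volume.
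\end{proof}

The prices themselves may be as large as $2\lambda$. The gap, however, stays bounded.

\begin{prop}\label{prop:gap}
We have $\limsup_{L\to\infty}\E_{\Q_\xi}[\gamma_L(0)]<\infty$.
\end{prop}
\begin{proof}
By stationarity it suffices to consider the fixed cube $\Lambda=\Lambda_L$, with $I=\xi\cap\Lambda$ and $J=\eta\cap\Lambda$, and to show $\E\sum_I\gamma=O(L^d)$. The gain from an additional red point at $z\in\Lambda$ is
\[
A(z)=\max\Big\{0,\ \max_{y\in J}\big(w(z,y)-b^+(y)\big)\Big\}\in[0,2\lambda].
\]
If $A(z)>0$, let $y(z)$ attain the inner maximum. For a.e.\ $z$ it is the partner of $z$ in the maximal weight matching of $(I\cup z,J)$.

Let $\xi'$ be a further independent Poisson process of unit intensity. The Mecke formula gives $\E\sum_Ia^+=\E\int_\Lambda A=\E\sum_{\xi'\cap\Lambda}A$. Since $(a^-,b^+)$ is a price system, $a^-\ge A$ on $I$. Hence
\begin{equation}\label{eq:mecke}
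\E\sum_{x\in I}\gamma(x)\le\E\Big[\sum_{z\in\xi'\cap\Lambda}A(z)-\sum_{x\in I}A(x)\Big].
\end{equation}
Take an optimal coupling $m$ and put $n(z,x)=\sum_{y\in\eta}m(\xi',\eta;z,y)\,m(\xi,\eta;x,y)$. This is an equivariant coupling of $\xi'$ and $\xi$ with mean cost at most $2^{p+1}\cp$. The bracket in \eqref{eq:mecke} is bounded by
\[
\sum_{z,x\in\Lambda}n(z,x)\big(A(z)-A(x)\big)+2\lambda\sum_{z\in\Lambda,\,x\notin\Lambda}n(z,x).
\]
The second term has expectation $o(L^d)$ by the estimate \eqref{eq:cross}. In the first term, summands with $A(z)=0$ are not positive. If $A(z)>0$, using $y(z)$ in the definition of $A(x)$ gives
\[
A(z)-A(x)\le c(x,y(z))\le2^p\big(c(z,x)+c(z,y(z))\big).
\]
Another application of the Mecke formula shows
\[
\E\sum_{z\in\xi'\cap\Lambda}c(z,y(z))\one_{A(z)>0}\le L^d\av{M_Lc}\le L^dv_L .
\]
Altogether, $\E\sum_I\gamma\le2^p(2^{p+1}\cp+v_L+o(1))L^d$.
\end{proof}

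\section{Alternating paths}\label{sec:paths}

Put $F_L(x,y)=M_L(x,y)\big(1-e^{-\gamma_L(x)}\big)$. We fix a sequence $L\to\infty$ along which
\[
\overline{M_L}\to m\qquad\text{and}\qquad\overline{F_L}\to F\qquad\text{weakly.}
\]
Then $m$ is an optimal coupling and $0\le F\le m$. Moreover,
\begin{equation}\label{eq:Fm}
F<m\qquad\C\text{-a.e.\ on }\{m>0\}.
\end{equation}
Indeed, let $D\subset\{F=m\}$ have finite measure. Then $\av{\one_DM_Le^{-\gamma_L}}\to0$. For each $K>0$,
\[
\av{\one_DM_L}\le e^K\av{\one_DM_Le^{-\gamma_L}}+K^{-1}\E_{\Q_\xi}[\gamma_L(0)],
\]
so $\av{\one_Dm}=0$ by Proposition \ref{prop:gap}.

To reach other optimal couplings we perturb the weights.

\begin{defi}
A \emph{test function} is a function of the form
\[
h(\omega;x,y)=\pm\one_{D_0}(y-x)\prod_{i=1}^j\one\big\{|\xi\cap(x+D_i)|=k_i,\ |\eta\cap(x+D_i)|=l_i\big\},
\]
where $j,k_i,l_i$ are nonnegative integers and $D_0,\dots,D_j$ are bounded axis-parallel boxes.
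\end{defi}

Test functions belong to $L^1(\C)$. By the $\pi$-$\lambda$ theorem, a coupling $n$ is determined by the numbers $\av{nh}$.

Fix a test function $h$ and put $\tau_L=\sqrt{\varepsilon_L}$. Let $M_L'$ be defined like $M_L$, but with the weights $w-\tau_Lh$. Since $h$ is integer valued, $M'_L$ is again a.s.\ unique. Passing to a subsequence, we may assume that $\overline{M_L'}\to m'$ weakly.

\begin{lem}\label{lem:perturbed}
The coupling $m'$ is optimal, and $\av{m'h}\le\av{nh}$ for every optimal coupling $n$.
\end{lem}
\begin{proof}
Comparing $M'_L$ with $n^L$ and using \eqref{eq:tight}, we obtain
\[
J_L(M_L')+\tau_L\av{M_L'h}\le v_L+\varepsilon_L+\tau_L\av{n^Lh}.
\]
Since $|h|\le1$, this gives $\limsup J_L(M_L')\le\cp$, and $m'$ is optimal by Lemma \ref{lem:compact}. Since $J_L(M_L')\ge v_L$, it also gives $\av{M_L'h}\le\av{n^Lh}+\tau_L$. Now let $L\to\infty$.
\end{proof}

The coupling $m_*=(m+m')/2$ is optimal as well. We call an edge \emph{fractional} if $0<m_*<1$ on it, and denote by $\Sigma$ the set of rooted fractional edges. Our aim is to show $\C(\Sigma)=0$. By \eqref{eq:tight} and Remark \ref{rem:selection},
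\begin{equation}\label{eq:slack}
s_L^\pm(e)\to0\quad\text{in probability, for every selected edge $e$ with }m_*(e)>0 .
\end{equation}
Also, any finitely many selected points lie in one cube with probability tending to one.

\begin{lem}\label{lem:paths}
Almost surely, the fractional edges form disjoint bi-infinite paths. In particular, $\C(\Sigma)\le2$.
\end{lem}
\begin{proof}
Along a cycle within one cube, the alternating sum of the costs equals the alternating sum of the slacks $s_L^+$. By \eqref{eq:slack}, the alternating sum of the costs therefore vanishes on every cycle of fractional edges. By \eqref{eq:null} and the Mecke formula, a.s.\ no cycle has this property. So the fractional edges form a forest.

Let $\beta$ be the intensity of the red and blue points which meet a fractional edge. A finite forest has no more edges than vertices. We apply this to the fractional edges of length at most $R$ inside $\Lambda_n$, take expectations, and let $n\to\infty$ and then $R\to\infty$. This gives $\C(\Sigma)\le\beta$. By \eqref{eq:mtp}, the degrees sum to $2\C(\Sigma)$ per unit volume. Every point which meets a fractional edge meets at least two, since $m_*$ has unit row and column sums. Hence all these degrees equal two.
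\end{proof}

For $(\omega,y)\in\Sigma$ we label the path through the root edge as
\[
\dots,\ x_{-1},\ y_{-1},\ x_0=0,\ y_0=y,\ x_1,\ y_1,\ \dots
\]
and write $e_n=(x_n,y_n)$. At a point of the path, $m$, $m'$ and $m_*$ vanish on all edges except the two path edges. Each of them thus takes values $\alpha$ and $1-\alpha$ alternately along the path, for some $\alpha$. Let
\[
S:\Sigma\to\Sigma,\qquad S(\omega,y)=(\theta_{x_1}\omega,y_1-x_1).
\]
This map comes from an equivariant bijection of the fractional edges, so it preserves the finite measure $\C|_\Sigma$.

If $e,e'$ are the two path edges at a selected point, then the nonnegative function $1-\overline{M_L}(e)-\overline{M_L}(e')$ converges weakly to $1-m(e)-m(e')=0$. It therefore converges in $L^1$, that is,
\begin{equation}\label{eq:onpath}
M_L\text{ contains $e$ or $e'$ with probability tending to one.}
\end{equation}

\begin{lem}\label{lem:Sinv}
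We have $F\circ S=F$ a.e.\ on $\Sigma$.
\end{lem}
\begin{proof}
By \eqref{eq:onpath} at $y_0$ and at $x_1$, we have $M_L(e_0)=1-M_L(x_1,y_0)=M_L(e_1)$ with probability tending to one. By \eqref{eq:gapconst} and \eqref{eq:slack}, $\gamma_L(x_1)-\gamma_L(x_0)\to0$ in probability. Hence $F_L(e_1)-F_L(e_0)\to0$ in probability, and the weak limits agree.
\end{proof}

Next we show that a small displacement of the root is likely to leave the entire infinite path intact. This is the reason for working with limits of finite minimisers. A superscript $t$ indicates that an object is computed from $\omega^t$, with the same tiling.

\begin{lem}\label{lem:continuity}
Let $\rho_t(\omega)=\sup_e|m_*(\omega^t;e)-m_*(\omega;e)|$, where the supremum runs over all edges. Then $\E_{\Q_\xi}[\rho_t]\to0$ as $t\to0$.
\end{lem}
\begin{proof}
Step 1: We show that for $N_L=M_L$ and for $N_L=M_L'$
\begin{equation}\label{eq:same}
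\lim_{t\to0}\limsup_{L\to\infty}\mathbb P(N_L^t\ne N_L)=0 .
\end{equation}
We treat $M_L'$; for $M_L$ replace $h$ by $0$. We may realise the Palm measure by adding to $\xi$ an independent uniform point $x\in\Lambda_1$. We then have to compare the matchings for $\xi\cup\{x\}$ and $\xi\cup\{x+t\}$, where $\norm t\le1/2$.

Given $(\xi,\eta)$, the values of $h$ on all edges depend on the position of the added point in $\Lambda_2$ only through a partition of $\Lambda_2$ into finitely many boxes, which we call cells. Their number $K$ does not depend on $L$ or $U$. Fix $R\ge2\sqrt d$ and discard the following events:
\begin{enumerate}[i)]
\item $B_R$ is not contained in one cube of the tiling;
\item in one of the two configurations, the added point has no partner in $B_R$;
\item $x$ and $x+t$ lie in different cells.
\end{enumerate}
The probability of i) tends to zero as $L\to\infty$. That of ii) is at most $CR^{-p}+o(1)$, since $\av{N_L}\to1$ and $\av{N_Lc}$ is bounded. That of iii) does not depend on $L$ and tends to zero with $t$.

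Outside these events, all edges not meeting the added point have the same weights in both configurations. If $x$ and $x+t$ have the same partner, the two matchings therefore coincide. Otherwise they have distinct partners $y,y'\in\eta\cap B_R$. Put $g=c(\cdot,y)-c(\cdot,y')$. Comparing the best matchings in which the added point is matched to $y$ and to $y'$ gives
\[
g(x)\le\zeta\le g(x+t),
\]
where $\zeta$ depends only on $L,U,\xi,\eta,y,y'$ and the cell of $x$. Conditionally on $(\xi,\eta,U)$, the probability of this case is at most
\[
K\sum_{y\ne y'\in\eta\cap B_R}\ \sup_{\zeta\in\R}\ \mathrm{Leb}\Big\{x\in\Lambda_1:|g(x)-\zeta|\le\sup_{\Lambda_1}|g(\cdot+t)-g|\Big\}.
\]
This bound does not depend on $L$ or $U$. It tends to zero a.s.\ as $t\to0$, because $g$ is continuous and, by \eqref{eq:null}, its distribution on $\Lambda_1$ has no atoms. Bounded convergence for the conditional probabilities and then $R\to\infty$ prove \eqref{eq:same}.

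Step 2: Fix $t$, and let $P_L(\omega)$ be the conditional probability given $\omega$ that $M_L^t\ne M_L$ or $(M_L')^t\ne M_L'$. For every edge $e$ we have $|\overline{M_L^t}(e)-\overline{M_L}(e)|\le P_L$, and likewise for $M'_L$. Let $P$ be a weak limit point of $P_L$. By Remark \ref{rem:selection}, a.s.\ $|m_*(\omega^t;e)-m_*(\omega;e)|\le P$ for all edges $e$. Hence $\E[\rho_t]\le\limsup_L\E[P_L]$, and \eqref{eq:same} concludes the proof.
\end{proof}

Define
\[
\Sigma_t=\big\{(\omega,y)\in\Sigma:\rho_t(\omega)<\min\{m_*(e_0),1-m_*(e_0)\}\big\}.
\]
By Lemmas \ref{lem:paths} and \ref{lem:continuity}, $\C(\Sigma\setminus\Sigma_t)\to0$ as $t\to0$. On $\Sigma_t$, all edges of the path through the root are still fractional in $\omega^t$. Since Lemma \ref{lem:paths} also holds for $\omega^t$, the two configurations have the same path through the root edge. In particular, $T_t(\Sigma_t)\subset\Sigma$ up to a null set.

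We now evaluate $F\circ T_t$ in two ways.

\begin{prop}\label{prop:invariance}
We have $F\circ T_t=F$ a.e.\ on $\Sigma_t$.
\end{prop}
\begin{proof}
Let $\varepsilon>0$. By martingale convergence there are $R>0$ and a function $G$ with values in $[0,1]$, depending only on $y$ and on the restriction of $\omega$ to $B_R$, such that $\int_\Sigma|F-G|\,d\C\le\varepsilon$. Since $S$ and $T_t$ preserve the measure, Lemma \ref{lem:Sinv} gives for every $n\ge1$
\begin{align*}
\int_{\Sigma_t}|F\circ T_t-F|\,d\C&=\int_{\Sigma_t}|F\circ S^n\circ T_t-F\circ S^n|\,d\C\\
&\le2\varepsilon+\int_{\Sigma_t}|G\circ S^n\circ T_t-G\circ S^n|\,d\C .
\end{align*}
On $\Sigma_t$ we have $S^nT_t(\omega,y)=(\theta_{x_n}\omega^t,y_n-x_n)$ and $S^n(\omega,y)=(\theta_{x_n}\omega,y_n-x_n)$. So the last integrand vanishes once $\norm{x_n}>R+\norm t$. The points $x_n$ are distinct, hence $\norm{x_n}\to\infty$. Let $n\to\infty$ and then $\varepsilon\to0$.
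\end{proof}

On $\Sigma$ put $g=c(\cdot,y_{-1})-c(\cdot,y_0)$ and $\delta_t=g(t)-g(0)$.

\begin{prop}\label{prop:increase}
Almost everywhere on $\Sigma_t\cap\{\delta_t>0\}$,
\[
F\circ T_t\ge F+(1-e^{-\delta_t})(m-F).
\]
\end{prop}
\begin{proof}
On this set, $(x_0,y_0)$ and $(x_0,y_{-1})$ are the two path edges at the moved point in $\omega^t$. Let $\sigma_L=(s_L^-)^t(x_0,y_{-1})$. By \eqref{eq:slack} applied to $\omega^t$, $\sigma_L\to0$ in probability. Using also \eqref{eq:onpath} for $\omega^t$, we see that with probability tending to one
\begin{enumerate}[i)]
\item $0,t,y_0,y_{-1}$ lie in one cube,
\item $M_L^t$ matches the moved point to $y_0$ or to $y_{-1}$,
\item $\sigma_L<\delta_t$.
\end{enumerate}
If in addition $e_0\in M_L$, then Lemma \ref{lem:move} applies with $y'=y_{-1}$ and $\delta=\delta_t$. It gives $e_0\in M_L^t$ and $\gamma_L^t(x_0)\ge\gamma_L(x_0)+\delta_t-\sigma_L$. Thus, whenever i)--iii) hold,
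\begin{align*}
F_L^t(e_0)&\ge M_L(e_0)\big(1-e^{-\gamma_L(x_0)-\delta_t}\big)-\sigma_L\\
&=F_L(e_0)+(1-e^{-\delta_t})\big(M_L(e_0)-F_L(e_0)\big)-\sigma_L .
\end{align*}
The $U$-average of the left hand side is $\overline{F_L}\circ T_t$, which converges weakly to $F\circ T_t$. Passing to weak limits proves the claim.
\end{proof}

\begin{thm}\label{thm:unique}
There is exactly one optimal coupling, and it is a matching.
\end{thm}
\begin{proof}
Suppose that $\C(\Sigma)>0$. At each red point of a path, $m$ is positive on one of the two path edges. So $\Sigma\cap\{m>0\}$ has positive measure. By \eqref{eq:null} and the stationarity of $\eta$, $\nabla g(0)\ne0$ a.e.\ on $\Sigma$. Hence there is a signed coordinate vector $u$ such that $\Sigma\cap\{m>0,\ u\cdot\nabla g(0)>0\}$ has positive measure. If $t$ is a sufficiently small positive multiple of $u$, then
\[
\C\big(\Sigma_t\cap\{m>0\}\cap\{\delta_t>0\}\big)>0 .
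\]
On this set, Proposition \ref{prop:increase} and \eqref{eq:Fm} give $F\circ T_t>F$. This contradicts Proposition \ref{prop:invariance}.

So $m_*$ takes values in $\{0,1\}$. It follows that $m=m'$ and that $m$ is a matching. By Lemma \ref{lem:perturbed}, $\av{mh}\le\av{nh}$ for every optimal coupling $n$. The coupling $m$ was fixed before $h$ was chosen, so this holds for all test functions $h$. Using $h$ and $-h$, we obtain $n=m$.
\end{proof}

We denote this matching by $\M$. The next corollary contains Theorem \ref{thm:main}.

\begin{cor}\label{cor:main}
Let $d\ge2$ and $p>0$. Let $\xi$ be a Poisson process and $\eta$ an independent stationary simple point process, both of unit intensity, such that $\cp<\infty$.
\begin{enumerate}
\item Every minimiser of \eqref{eq:cp} is a.s.\ equal to $\M(\xi,\eta)$. If the law of $\eta$ is isometry invariant, then $\M$ commutes with isometries.
\item If $N_L$ satisfies \eqref{eq:almost}, then $\E|N_L\setminus\M|=o(L^d)$.
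\item The matching $\M$ is $p$-minimal. If $p<1$, it is the only translation invariant $p$-minimal perfect matching with finite mean cost.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The first assertion follows from Theorem \ref{thm:unique} and Remark \ref{rem:random}. The second holds because conjugating $\M$ by an isometry gives an optimal coupling.

(2) Define $n_L$ by
\[
\av{n_L\varphi}=L^{-d}\,\E\sum_{(x,y)\in N_L}\varphi(\omega;x,y),\qquad\varphi\ge0 .
\]
Each point of $\Lambda_L$ lies on at most one edge of $N_L$, so $n_L$ is a subcoupling by \eqref{eq:mtp}. By \eqref{eq:almost}, Lemma \ref{lem:compact} and Theorem \ref{thm:unique}, $n_L\to\M$ weakly. Testing with $\M\in L^1(\C)$ yields $L^{-d}\,\E|N_L\cap\M|\to1$.

(3) Since $\overline{M_L}\to\M$ weakly, any finitely many selected edges of $\M$ belong to $M_L$ and lie in one cube with probability tending to one. Rematching them cannot lower their cost, by the maximality of $M_L$.

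Now let $p<1$, and let $N$ be an invariant perfect matching whose typical edge $X$ satisfies $\E\norm X^p<\infty$. The expected number of its edges with exactly one endpoint in $\Lambda_L$ is at most
\begin{equation}\label{eq:boundary}
2L^d\,\E\min\{1,\sqrt d\norm X/L\}=o(L^{d-p}),
\end{equation}
by dominated convergence. The same holds for $\M$. Let $Z$ be the set of endpoints of the edges of $N$ contained in $\Lambda_L$. Rematch $Z$ by using all edges of $\M$ within $Z$ and pairing the remaining points arbitrarily. By \eqref{eq:boundary} there are $o(L^{d-p})$ remaining points on average, and each new edge costs at most $(\sqrt dL)^p$. If $N$ is $p$-minimal, the expected cost of its edges within $\Lambda_L$ is therefore at most $(\cp+o(1))L^d$. Hence $N$ minimises \eqref{eq:cp}, and $N=\M$ by (1).
\end{proof}

Finally, we return to \eqref{eq:finite}. Let $\eta$ be Poisson and $L^d=n$, and let $C_n$ be the minimum in \eqref{eq:finite} for two independent uniform samples of size $n$ in $\Lambda_L$. We construct the samples from $\xi\cap\Lambda_L$ and $\eta\cap\Lambda_L$ by adding or deleting uniformly chosen points. On average this changes at most $\sqrt n$ points of each colour. We need the bound
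\begin{equation}\label{eq:value}
\limsup_{n\to\infty}\E[C_n]/n\le\cp .
\end{equation}
For $p<1$ it follows by using the edges of $\M$ between sample points and pairing the rest arbitrarily, since \eqref{eq:boundary} holds and $\sqrt nL^p=o(n)$. For $d\ge3$ and $p\ge1$ it is part of the identification of the thermodynamic limit with $\cp$ in \cite{HW26}, which is used nowhere else in this article.

\begin{cor}\label{cor:finite}
Let $d$ and $p$ be as in Theorem \ref{thm:main}. Any random perfect matching of the two samples with expected cost $\E[C_n]+o(n)$ has on average $n-o(n)$ edges in common with $\M$. In particular, it differs from the optimal matching of the samples in $o(n)$ edges on average, and the optimal matching converges locally to $\M$.
\end{cor}
\begin{proof}
Keep only the edges whose endpoints belong to $\xi$ and $\eta$. By \eqref{eq:value}, the resulting partial matchings satisfy \eqref{eq:almost}, and Corollary \ref{cor:main} applies.
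\end{proof}

\end{document}
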